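\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsthm,amsmath,a4wide}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\low}{low}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The non-Abelian Toda lattice in thermal equilibrium and exact Lyapunov exponents of random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study matrix valued orthogonal polynomials (MVOPs) whose recurrence coefficients follow the thermal equilibrium distribution of the non-Abelian Toda lattice. The corresponding Lax operators include the real and complex Gaussian band matrices and Wegner's orbital model. We give exact formulas for all Lyapunov exponents and for the density of states, for every matrix size $N$ and every real energy. Toda deformations of the weight show that the spectral data form a gamma process, and this relates the density of states to the localization length. For the Gaussian band matrix with $2N+1$ diagonals and Dyson index $\beta=1,2$, the mean localization length is exactly $\beta N(N+1)/2$. As $N\to\infty$, its averages over energy windows obey the law predicted by Fyodorov and Mirlin. The $2\times2$ case is worked out explicitly.
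\end{abstract}

\section{Introduction}

In Flaschka's variables, the Toda lattice is the system
\begin{equation}
\dot b_n=a_n^2-a_{n+1}^2,\qquad \frac{d}{dt}a_n^2=a_n^2(b_{n-1}-b_n).
\end{equation}
On the half line, the unknowns are the recurrence coefficients of a family of orthonormal polynomials, and the flow multiplies the orthogonality measure by $e^{-tx}$. In thermal equilibrium the $b_n$ are independent Gaussian variables, and the $a_n^2$ are independent gamma variables whose shape parameter $P$ is called the pressure. The Lax operator is then a random Jacobi matrix which, like Dyson's disordered chain \cite{Dyson}, can be solved exactly. Spohn \cite{Spohn}, see also \cite{GM}, showed that its density of states is the derivative in $P$ of the explicit measure found in \cite{ABG,DS} for $\beta$-ensembles at high temperature. This result is the starting point of the hydrodynamic theory of the lattice. It rests on the joint eigenvalue density of Dumitriu and Edelman \cite{DE}.

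The non-Abelian Toda lattice \cite{Bruschi,GeK} is related in the same way to $N\times N$ matrix valued orthogonal polynomials, which we normalize by
\begin{equation}\label{eq:TTRR}
xQ_n(x)=A_{n+1}Q_{n+1}(x)+B_nQ_n(x)+A_n^\ast Q_{n-1}(x),\qquad Q_0=I,\quad Q_{-1}=0.
\end{equation}
Dea\~no, Morey and Rom\'an \cite{DMR} derived Toda-type equations and Lax pairs for a class of deformations of the weight $W$ that includes $e^{-tv(x)}W$ with $v$ a polynomial. The flow on finite band matrices is treated in \cite{AT}, and large degree asymptotics for deterministic weights can be found in \cite{DR,Alves}. In thermal equilibrium, the pairs $(A_n,B_n)$ are independent, real ($\beta=1$) or complex ($\beta=2$), with density proportional to
\begin{equation}\label{eq:Gibbsblock}
|\det A|^{2P-\beta N}\exp\left(-\tr AA^\ast-\tfrac12\tr B^2\right),\qquad B=B^\ast,\quad P>\tfrac\beta2(N-1).
\end{equation}
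The scalar method does not carry over, since joint eigenvalue densities of block Jacobi matrices are available only in special cases \cite{RV}.

For $P=\beta N/2$, the Lax operator is Wegner's orbital model \cite{Wegner}, one of the standard random band matrices. At a real energy $E$ it has Lyapunov exponents $\gamma_1(E)\geq\dots\geq\gamma_N(E)$, and $\ell(E)=N/\gamma_N(E)$ is the localization length, measured in sites; see \cite{MS} for its relation with the decay of eigenfunctions. Casati, Molinari and Izrailev \cite{CMI} observed numerically that $\ell$ is of order $N^2$. Fyodorov and Mirlin \cite{FM} derived from a $\sigma$-model that it is proportional to $N^2$ times the square of the semicircle density. Rigorous upper bounds were given by Schenker \cite{Schenker} and improved in \cite{PSSS,CS,CPSS}. Drogin \cite{Drogin} reached the order $N^2$, and delocalization on shorter scales was proved by Yau and Yin \cite{YY} and by Erd\H{o}s and Riabov \cite{ER}. These results identify the exponent $2$, but not the constant or the dependence on the energy. Exact Lyapunov spectra are known for products of invariant Gaussian matrices \cite{Newman}, which cover the chiral model $B_n=0$ at $E=0$ \cite{Shapiro}. We are not aware of an exact formula for the Lyapunov exponents or the density of states of \eqref{eq:Gibbsblock} with $N\geq2$.

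The main goal of this paper is to give such formulas. Let $\theta=\beta/2$, $Z_0=1$, and for $1\leq k\leq N$
\[
Z_k=\int_{0<y_1<\dots<y_k<1}\ \prod_{i<j}\frac{(y_j-y_i)^\beta}{(1-y_iy_j)^{\theta}}\prod_{i=1}^k
\frac{y_i^{P-1-\theta(N-1)}(1-y_i)^{\theta(N-k)}}{\sqrt{1-y_i^2}}\exp\left(\frac{E^2}{2}\,\frac{1-y_i}{1+y_i}\right)dy .
\]
We prove that the Lyapunov exponents and the density of states per block are
\begin{equation}\label{eq:intro}
\gamma_k(E)=\frac12\,\frac{\partial}{\partial P}\log\frac{Z_{k-1}}{Z_k},\qquad
\rho(E)=\frac1{\sqrt{2\pi}}\,\frac{\partial}{\partial P}\,\frac{Z_{N-1}}{Z_N}.
\end{equation}
We work with a larger family, with $N$ independent pressures, which also contains the Gaussian band matrix with the sharp cutoff $|i-j|\leq N$.

The paper is organized as follows. Section \ref{sec:Gibbs} introduces the Gibbs measures and the transfer matrices. In Section \ref{sec:Lyap} we enlarge the transfer matrix dynamics by the Christoffel--Darboux kernel, find an explicit invariant measure, and compute all Lyapunov exponents (Theorem \ref{thm:Lyap}). In Section \ref{sec:Toda} we use Toda deformations of the weight to identify the law of the spectral data (Theorem \ref{thm:gamma}), and we deduce the density of states (Theorem \ref{thm:DOS}). Section \ref{sec:band} contains the consequences for band matrices and a $2\times2$ example.

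\section{Gibbs measures and transfer matrices}\label{sec:Gibbs}

Throughout, $\F=\R$ and $\beta=1$, or $\F=\C$ and $\beta=2$, and $\theta=\beta/2$. We fix an $N$-periodic sequence $p=(p_i)_{i\in\Z}$ of positive numbers. The symbol $\partial=\sum_{j=1}^N\partial/\partial p_j$ denotes the derivative with respect to a common shift of all $p_i$.

\begin{definition}\label{def:Gibbs}
The Gibbs measure with pressures $p$ is the law of the Hermitian matrix $L=(L_{ij})_{i,j\in\Z}$ over $\F$ with $L_{ij}=0$ for $|i-j|>N$, whose entries with $0\leq j-i\leq N$ are independent and have Lebesgue densities proportional to
\[
e^{-x^2/2}\quad(j=i),\qquad e^{-|x|^2}\quad(0<j-i<N),\qquad |x|^{2p_i-\beta}e^{-|x|^2}\quad(j=i+N).
\]
\end{definition}

Thus $|L_{i,i+N}|^2$ is a gamma variable of shape $p_i$. The indices $nN+1,\dots,nN+N$ form the block $n$. We write $B_n$ for the diagonal blocks of $L$ and $A_n$ for the block in position $(n-1,n)$, which is lower triangular and almost surely invertible. The pairs $(A_n,B_n)$ are independent and identically distributed, and
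\begin{equation}\label{eq:s}
\E\, A_n^\ast A_n=\diag(s_1,\dots,s_N),\qquad s_j=p_j+\theta(N-j),\qquad S:=\sum_{j=1}^Ns_j .
\end{equation}

\begin{rmk}\label{rmk:models}
The choice $p_j=\theta$ gives the Gaussian band matrix, that is, the GOE or GUE with the entries $|i-j|>N$ set to zero. The choice $p_j=P-\theta(N-j)$ gives \eqref{eq:Gibbsblock}. Indeed, if $A$ is distributed as in \eqref{eq:Gibbsblock} and we write it as a unitary matrix times a lower triangular one, then the triangular factor has independent entries as in Definition \ref{def:Gibbs}, up to phases on the diagonal. Applying this from right to left, we see that finite sections of the two models have the same law up to conjugation by a block diagonal unitary matrix. This does not affect the quantities that we compute. Wegner's model corresponds to $p_j=\theta j$.
\end{rmk}

Almost surely $\sum\|A_n\|^{-1}$ diverges in both directions. By Carleman's criterion \cite[Chapter VII]{Ber}, $L$ and its restrictions to half lines are essentially self-adjoint on finitely supported vectors. Hence, if band matrices of the same bandwidth converge entrywise to one of these operators, they converge in the strong resolvent sense, and the entries of any bounded continuous function of them converge. We use this fact for finite sections and for changes of the pressures.

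Let $L_+$ be the restriction of $L$ to the blocks $n\geq0$. Its spectral matrix measure $W$ is defined by requiring that $W(f):=\int f\,dW$ be the upper left $N\times N$ block of $f(L_+)$. The polynomials \eqref{eq:TTRR} are orthonormal with respect to $W$, see \cite{DPS}. The density of states is the measure $\mathcal N$ of mass $N$ given by
\[
\int g\,d\mathcal N=\E\sum_{j=1}^Ng(L)_{jj}.
\]

Fix $E\in\R$. Let $U$ be a solution of $LU=EU$ with $k$ columns and blocks $U(n)$, and put $X_n=U(n)$ and $R_n=A_{n+1}U(n+1)$. Then
\begin{equation}\label{eq:transfer}
\begin{pmatrix}X_n\\R_n\end{pmatrix}=T_n\begin{pmatrix}X_{n-1}\\R_{n-1}\end{pmatrix},\qquad
T_n=\begin{pmatrix}0&A_n^{-1}\\-A_n^\ast&(E-B_n)A_n^{-1}\end{pmatrix}.
\end{equation}
The matrices $T_n$ preserve the Wronskian $X^\ast R-R^\ast X$, and $\E\log\|T_n^{\pm1}\|<\infty$. Their Lyapunov exponents are therefore of the form $\pm\gamma_1,\dots,\pm\gamma_N$, with $\gamma_1\geq\dots\geq\gamma_N\geq0$, see \cite{BL}.

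For $1\leq k\leq N$, a \emph{frame} is a pair $X,R\in\F^{N\times k}$ such that $\binom XR$ has rank $k$ and $X^\ast R$ is Hermitian. The linear maps preserving the Wronskian form a connected group, isomorphic to $Sp(2N,\R)$ or $U(N,N)$. By Witt's theorem it acts transitively on frames, so the frames form a connected real analytic manifold. This manifold carries the smooth measure
\[
d\mu_k=\delta(X^\ast R-R^\ast X)\,dX\,dR,
\]
where $\delta$ is the Dirac measure on skew-Hermitian matrices. The group preserves $\mu_k$, since its elements have determinant of modulus one.

\section{Lyapunov exponents}\label{sec:Lyap}

\subsection{An invariant measure}

We follow a frame together with the Gram matrix of the solution up to the current site. For the solution $U(n)=Q_n(E)$, this Gram matrix is the Christoffel--Darboux kernel.

\begin{definition}
A \emph{state} is a triple $(K,X,R)$, where $(X,R)$ is a frame and $K$ is a Hermitian $k\times k$ matrix with $K>X^\ast X$. The group $GL_k(\F)$ acts freely on states by $(K,X,R)\mapsto(g^\ast Kg,Xg,Rg)$.
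\end{definition}

For a positive definite $N\times N$ matrix $Y$, write $Y=FF^\ast$ with $F$ upper triangular with positive diagonal, and put $d_j(Y)=F_{jj}^2$. These numbers are Schur complements, so they are increasing and homogeneous of degree one in $Y$. For a state, with $X_{(j)}$ the $j$-th row of $X$, we set
\begin{equation}\label{eq:qj}
q_j=d_j(I-XK^{-1}X^\ast)=\frac{\det K_{(j-1)}}{\det K_{(j)}},\qquad K_{(j)}=K-\sum_{l>j}X_{(l)}^\ast X_{(l)} .
\end{equation}
With $H=X^\ast R$ and $\alpha_j=p_j-1-\theta(j-1)$, we define
\begin{align}
\mathcal E&=\tr(RK^{-1}R^\ast)-E\tr(K^{-1}H)-\tfrac12\tr\big((K^{-1}H)^2\big),\\
\pi_p(K,X,R)&=(\det K)^{-2-\beta(N-1)}\,e^{-\mathcal E}\prod_{j=1}^Nq_j^{\alpha_j},\label{eq:pi}
\end{align}
and $\pi_p=0$ if $K>X^\ast X$ fails. Under $g\in GL_k(\F)$, the factors $dK$, $dX\,dR$ and $\delta$ are multiplied by $|\det g|$ to the powers $2+\beta(k-1)$, $2\beta N$ and $2-\beta(k+1)$. Hence the measure $\pi_p\,dK\,d\mu_k$ is $GL_k(\F)$-invariant.

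We advance one site at a time. At the site $i$, the rows of $X$ are the rows $U_{i-N+1},\dots,U_i$ of the solution, and $R_{(j)}=\sum_{l>i}L_{i-N+j,l}U_l$. Let $b=L_{i+1,i+1}$, and let $\mathsf h=\binom ah$, with $a\in\F$ and $h\in\F^{N-1}$, be the column of the $N$ entries above $b$. The next row of $U$ is $v=a^{-1}R_{(1)}$, and the state at the site $i+1$ is
\begin{equation}\label{eq:step}
K'=K+v^\ast v,\qquad X'=\begin{pmatrix}\widehat X\\v\end{pmatrix},\qquad
R'=\begin{pmatrix}\widehat R-hv\\(E-b)v-\mathsf h^\ast X\end{pmatrix},
\end{equation}
where the hat deletes the first row. This step is linear and invertible in $(X,R)$, it preserves the Wronskian, and it commutes with $GL_k(\F)$. The $N$ steps across a block give \eqref{eq:transfer} and $K_n=K_{n-1}+X_n^\ast X_n$.

\begin{prop}\label{prop:inv}
Let $a,h,b$ be distributed as in Definition \ref{def:Gibbs}, with $|a|^2$ of shape $p_1$. The random step \eqref{eq:step} carries the measure $\pi_{(p_1,\dots,p_N)}\,dK\,d\mu_k$ to $\pi_{(p_2,\dots,p_N,p_1)}\,dK\,d\mu_k$.
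\end{prop}

\begin{proof}
For fixed $a,h,b$ the step preserves $dK\,d\mu_k$. The density of the image at a state $(K',X',R')$ is therefore $\E\,\pi_p(K,X,R)$, where $(K,X,R)$ is the preimage. By invariance we may take $K'=I$. Let $v$ and $r$ be the last rows of $X'$ and $R'$, and put $c=b-E$ and $q=1-vv^\ast$. Then
\[
K^{-1}=I+q^{-1}v^\ast v,\qquad \det K=q=q_N',\qquad q_{j+1}=q_j'\quad(j<N),
\]
\[
\mathsf h^\ast X=-cv-r,\qquad H'=H-X^\ast\mathsf hv-v^\ast\mathsf h^\ast X-cv^\ast v .
\]
We introduce
\[
\omega=\begin{pmatrix}h\\c\end{pmatrix}+R'v^\ast,\qquad z=H'v^\ast-r^\ast,\qquad
\tilde c=\frac{c+2\re(rv^\ast)-vH'v^\ast}{q},\qquad m=\mathsf h^\ast XK^{-1}X^\ast\mathsf h .
\]

For any row vector $u$ and any scalar $t$ we have
\[
(u+tv)K^{-1}(u+tv)^\ast+|t|^2=|u|^2+q^{-1}|t+uv^\ast|^2 .
\]
We apply this to the rows $av$ and $R'_{(j)}+h_jv$ of $R$, and to $r+cv$. Adding the results gives
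\begin{equation}\label{eq:id1}
\tr(RK^{-1}R^\ast)+|\mathsf h|^2+m+c^2=\tr(R'R'^\ast)+q^{-1}\big(|a|^2+|\omega|^2\big).
\end{equation}
Next, the matrix $O=\begin{pmatrix}I&-v^\ast/\sqrt q\\v&\sqrt q\end{pmatrix}$ satisfies
\[
O^\ast\begin{pmatrix}K&0\\0&1\end{pmatrix}O=I,\qquad
O^\ast\begin{pmatrix}-H&X^\ast\mathsf h\\\mathsf h^\ast X&c\end{pmatrix}O=\begin{pmatrix}-H'&z/\sqrt q\\z^\ast/\sqrt q&\tilde c\end{pmatrix}.
\]
Comparing the traces of the first and second powers, we get
\begin{equation}\label{eq:id2}
c-\tr(K^{-1}H)=\tilde c-\tr H',\qquad
\tr\big((K^{-1}H)^2\big)+2m+c^2=\tr(H'^2)+2q^{-1}|z|^2+\tilde c^2 .
\end{equation}
We add to \eqref{eq:id1} the first identity in \eqref{eq:id2} times $E$ and the second one times $-\frac12$:
\begin{equation}\label{eq:id3}
\mathcal E+|\mathsf h|^2+\tfrac12b^2=\mathcal E'+q^{-1}\big(|a|^2+|\omega|^2-|z|^2\big)-\tfrac12\tilde c^2+E\tilde c+\tfrac12E^2 .
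\end{equation}

The first row of $X$ is given by $aX_{(1)}^\ast=z-X'^\ast\omega$, and $K_{(1)}=I-X'^\ast X'$. So $\tau:=|a|^2q_1$ satisfies
\[
|a|^2=\tau+(z-X'^\ast\omega)^\ast(I-X'^\ast X')^{-1}(z-X'^\ast\omega),
\]
and the preimage is a state exactly when $\tau>0$. Using $X'(I-X'^\ast X')^{-1}=(I-X'X'^\ast)^{-1}X'$, we obtain
\[
|a|^2+|\omega|^2-|z|^2=\tau+(\omega-X'z)^\ast(I-X'X'^\ast)^{-1}(\omega-X'z).
\]
Write $I-X'X'^\ast=FF^\ast$ with $F$ upper triangular and $F_{jj}^2=q_j'$, and put $\zeta=q^{-1/2}F^{-1}(\omega-X'z)$. The last entry of $\zeta$ is $\zeta_N=\tilde c$, which is real. Thus \eqref{eq:id3} becomes
\begin{equation}\label{eq:energy}
\mathcal E+|\mathsf h|^2+\tfrac12b^2=\mathcal E'+\frac\tau q+\sum_{j<N}|\zeta_j|^2+\tfrac12(\zeta_N+E)^2 .
\end{equation}

It remains to integrate. The map $(h,b)\mapsto\zeta$ is affine and triangular, with $dh\,db=q\prod_{j<N}(qq_j')^\theta\,d\zeta$. For fixed $h,b$ we have $d|a|^2=d\tau$ and $|a|^{2(p_1-1)}q_1^{\alpha_1}=\tau^{p_1-1}$. The integral in $\tau$, divided by $\Gamma(p_1)$, is $q^{p_1}$, and the integral in $\zeta$ cancels the normalizing constant of $(h,b)$. Hence
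\[
\E\,\pi_p(K,X,R)=e^{-\mathcal E'}\,q^{-2-\beta(N-1)+p_1+1+\theta(N-1)}\prod_{j<N}(q_j')^{\alpha_{j+1}+\theta}.
\]
The exponent of $q=q_N'$ is $p_1-1-\theta(N-1)$, and $\alpha_{j+1}+\theta=p_{j+1}-1-\theta(j-1)$. This is \eqref{eq:pi} for the shifted pressures.
\end{proof}

\begin{rmk}
The change of variables in this proof is a block version of the double commutation method for adding an eigenvalue to a Jacobi operator \cite{GT}. Equation \eqref{eq:energy} expresses the conservation of $\tr L^2$ under it. Obtaining an invariant measure from a measure preserving change of variables is the idea behind the solvable random continued fractions of \cite{LS} and the detailed balance condition of \cite{CrS}.
\end{rmk}

After $N$ steps, Proposition \ref{prop:inv} returns the original measure. We now pass to orbits. A measurable section identifies the set of states with the product of the orbit space and $GL_k(\F)$, and the step acts on the second factor by translations. The measure $\pi_p\,dK\,d\mu_k$ is the product of Haar measure and a measure on the orbit space. The latter is proportional to the image of $\pi_p(I,X,R)\,d\mu_k$, and it is invariant for the Markov chain of the orbits of $(K_n,X_n,R_n)$. We show next that it is finite.

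\subsection{The partition functions}

For $y\in(0,1]^N$ we define the spherical function
\begin{equation}\label{eq:Phi}
\Phi_p(y)=\int\prod_{j=1}^Nd_j\big(O\diag(y)O^\ast\big)^{\alpha_j}\,dO,
\end{equation}
where $dO$ is the Haar probability measure on $O(N)$ or $U(N)$. We put $Z_0=1$ and $Z_k=Z_k(p,E)=\int F_k(y)\,dy$, the integral being over $0<y_1<\dots<y_k<1$, with
\begin{equation}\label{eq:Fk}
F_k(y)=\Phi_p(y_1,\dots,y_k,1,\dots,1)\prod_{i<j}\frac{(y_j-y_i)^\beta}{(1-y_iy_j)^\theta}
\prod_{i=1}^k\frac{(1-y_i)^{\theta(N-k)}}{\sqrt{1-y_i^2}}\exp\left(\frac{E^2}2\,\frac{1-y_i}{1+y_i}\right).
\end{equation}
A common shift of the pressures by $\varepsilon$ multiplies $F_k$ by $\prod y_i^\varepsilon$. For \eqref{eq:Gibbsblock} all the $\alpha_j$ are equal, so $\Phi_p(y)=\prod y_i^{P-1-\theta(N-1)}$ and we recover the integrals of the introduction. For $\beta=2$ and general $p$, the Gelfand--Naimark formula \cite{GN} gives
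\begin{equation}\label{eq:GN}
\Phi_p(y)=\frac{1!\,2!\cdots(N-1)!\ \det\big(y_i^{p_j-1}\big)}{\prod_{i<j}(y_j-y_i)(p_j-p_i)} .
\end{equation}

\begin{lem}\label{lem:law}
The integral $Z_k$ is finite, and so is the measure $\pi_p(I,X,R)\,d\mu_k$. Under its normalization, the ordered eigenvalues of $I-X^\ast X$ have density $F_k/Z_k$.
\end{lem}

\begin{proof}
Let $x_i=1-y_i$ be the eigenvalues of $X^\ast X$, and $x=\diag(x_i)$. To integrate over $R$ we may assume $X=\binom{x^{1/2}}0$. Write $R=\binom{x^{-1/2}H}{R''}$, so that $dR=(\det x)^{-\theta k}dH\,dR''$. The factor $\delta$ restricts $H$ to be Hermitian, and
\[
\mathcal E=\tr(R''R''^\ast)+\sum_i\left(\frac{1+y_i}{2x_i}H_{ii}^2-EH_{ii}\right)+\sum_{i<j}\frac{1-y_iy_j}{x_ix_j}|H_{ij}|^2 .
\]
The Gaussian integral of $e^{-\mathcal E}$ is a constant times
\[
\prod_{i<j}(1-y_iy_j)^{-\theta}\prod_ix_i^{1/2-\theta}(1+y_i)^{-1/2}\exp\left(\frac{E^2x_i}{2(1+y_i)}\right).
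\]
In the singular value decomposition, $dX$ is a constant times $\prod x_i^{\theta(N-k+1)-1}\prod_{i<j}|x_i-x_j|^\beta\,dx$ times Haar measures. The Haar average of $\prod q_j^{\alpha_j}$ is \eqref{eq:Phi}, and the product of these factors is $F_k$.

For finiteness, consider first $X\in\F^{N\times m}$ with $X^\ast X<I$. The substitution $X_{(j)}=\xi_jK_{(j)}^{1/2}$ gives $q_j=1-|\xi_j|^2$ and $dX=\prod_jq_j^{\theta(j-1)}d\xi_j$. Therefore
\[
\int\prod_jq_j^{\alpha_j}\,dX=\prod_j\int_{|\xi|<1}(1-|\xi|^2)^{p_j-1}d\xi<\infty .
\]
It follows that $\Phi_p(y_1,\dots,y_m,1,\dots,1)\prod_{i<j\leq m}|y_j-y_i|^\beta$ is integrable over $(0,\frac12]^m$. On the region where exactly $m$ of the $y_i$ are at most $\frac12$, the function $F_k$ is bounded by a constant times this expression times $\prod_{i>m}(1-y_i)^{-1/2}$. Here we use $(y_j-y_i)^2\leq1-y_iy_j$, and the fact that replacing the $y_i\geq\frac12$ by $1$ changes each $d_j$ by a factor at most $2$. Hence $Z_k<\infty$.
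\end{proof}

Since $Z_k$ is finite for all positive pressures, it is smooth in $E$ and in the common shift of $p$, and $\sum_i\log y_i$ is integrable with respect to $F_k$.

\subsection{The Lyapunov spectrum}

We need one auxiliary fact, of Furstenberg type, before the main theorem.

\begin{lem}\label{lem:growth}
Let $K_0>0$, and let $(X_0,R_0)$ be a random frame, independent of $(A_n,B_n)_{n\geq1}$, whose law is absolutely continuous with respect to $\mu_k$. Then, almost surely,
\[
\lim_{n\to\infty}\frac1n\log\det K_n=2(\gamma_1+\dots+\gamma_k),\qquad K_n=K_0+\sum_{m=1}^nX_m^\ast X_m .
\]
\end{lem}

\begin{proof}
By Oseledets' theorem, every $k$-dimensional space of solutions has a basis whose exponents are at most $\gamma_1,\dots,\gamma_k$. These numbers are nonnegative, so Hadamard's inequality gives the upper bound, for all frames at once.

For the lower bound we use $K_{n+1}\geq\min(1,\|A_{n+1}\|^{-2})(X_n^\ast X_n+R_n^\ast R_n)$. It is thus enough to show that the exterior product of the columns of $\binom{X_n}{R_n}$ has exponent $\gamma_1+\dots+\gamma_k$. Given the matrices $T_n$, the elements of $\bigwedge^k\F^{2N}$ with a smaller exponent form a linear subspace. Since $T_n\cdots T_1$ preserves the Wronskian, its first $k$ right singular vectors can be chosen to form a frame, so the norm of $\bigwedge^k(T_n\cdots T_1)$ is attained on a frame. Hence the subspace does not contain the exterior products of all frames. The exceptional frames then form a proper analytic subset of a connected manifold, which is $\mu_k$-null.
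\end{proof}

\begin{theorem}\label{thm:Lyap}
For every $N\geq1$, all positive pressures, every $E\in\R$ and $1\leq k\leq N$,
\begin{equation}\label{eq:Lyap}
\gamma_1(E)+\dots+\gamma_k(E)=-\frac12\,\partial\log Z_k=\frac1{2Z_k}\int\Big(\sum_{i=1}^k\log\frac1{y_i}\Big)F_k(y)\,dy .
\end{equation}
\end{theorem}

\begin{proof}
Take $K_0=I$, and distribute $(X_0,R_0)$ according to the normalization of $\pi_p(I,X,R)\,d\mu_k$, independently of $(A_n,B_n)_{n\geq1}$. By Proposition \ref{prop:inv} and Lemma \ref{lem:law}, the increments
\[
\log\det K_n-\log\det K_{n-1}=-\log\det(I-X_nK_n^{-1}X_n^\ast)
\]
form a stationary integrable sequence, with mean $-\partial\log Z_k$. By Birkhoff's theorem, $\frac1n\log\det K_n$ converges almost surely and in $L^1$ to a variable with this mean. By Lemma \ref{lem:growth}, that variable is the constant $2(\gamma_1+\dots+\gamma_k)$.
\end{proof}

\begin{corollary}
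For each $E$, almost surely, the $k$-th largest eigenvalue of the Christoffel--Darboux kernel $\mathcal K_n=\sum_{m\leq n}Q_m(E)^\ast Q_m(E)$ is $\exp\big(n\,\partial\log(Z_{k-1}/Z_k)+o(n)\big)$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:growth} to $U(n)=Q_n(E)\xi$, with $\xi$ an independent Gaussian $N\times k$ matrix. The initial frame $(\xi,(E-B_0)\xi)$ has an absolutely continuous law. This bounds $\|\bigwedge^k\mathcal K_n\|$ from below. The upper bound of the lemma applies to all principal $k\times k$ minors of $\mathcal K_n$, and hence to $\tr\bigwedge^k\mathcal K_n$.
\end{proof}

\section{Toda deformations of the random weight}\label{sec:Toda}

\subsection{Lax equation and Liouville formula}

In this subsection $L$ is the section on the sites $1,\dots,n$, with $n\geq2N$, and the pressures need not be periodic. Its density on the real vector space $\mathcal V$ of Hermitian band matrices is proportional to
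\[
\varrho(L)=e^{-\tr L^2/2}\prod_i|L_{i,i+N}|^{2p_i-\beta}.
\]
For Hermitian $Y$, let $\low(Y)$ be its strictly lower triangular part plus half of its diagonal. For a smooth real function $g$ we consider the Lax equation
\begin{equation}\label{eq:Lax}
\dot L=V(L):=[L,M],\qquad M=\low(g(L)).
\end{equation}
The right hand side is Hermitian because $M+M^\ast$ commutes with $L$, and it lies in $\mathcal V$ because $M$ is lower triangular.

The equation is solved by the classical factorization method \cite{Symes}. Let $e^{tg(L)}=GG^\ast$, with $G$ lower triangular with positive diagonal. Then $L(t)=G^{-1}LG$ satisfies $G^{-1}\dot G=\low(g(L(t)))$, so it solves \eqref{eq:Lax}. Moreover, for any function $f$,
\begin{equation}\label{eq:flow}
\log G_{ii}^2=\int_0^tg(L(s))_{ii}\,ds,\qquad f(L(t))=G^{-1}(fe^{tg})(L)\,(G^\ast)^{-1}.
\end{equation}
In particular the weight evolves into $e^{tg(x)}W$, up to a constant congruence. For polynomial $g$, these are the polynomial Toda flows of \cite[Section 4]{DMR} with $\Lambda(x)=x$, written for orthonormal polynomials.

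\begin{lem}\label{lem:div}
We have $\varrho^{-1}\operatorname{div}(\varrho V)=\sum_ie_i\,g(L)_{ii}$, where
\[
e_i=\begin{cases}-p_i-\theta(N-i),&i\leq N,\\ p_{i-N}-p_i,&N<i\leq n-N,\\ p_{i-N}+\theta(N-1-n+i),&i>n-N.\end{cases}
\]
\end{lem}

\begin{proof}
Let $\pr(Y)$ be the Hermitian matrix with the same strictly upper part as $Y$ and with diagonal $\re Y_{ii}$. The differential of $V=\pr[L,M]$ is $\delta L\mapsto\pr[\delta L,M]+\pr[L,\delta M]$.

For $i\leq j$, the $(i,j)$ entry of the first term is $(M_{jj}-M_{ii})\delta L_{ij}$ plus terms involving entries of $\delta L$ farther from the diagonal. Its trace on $\mathcal V$ is therefore $\theta\sum_{0<j-i\leq N}(g(L)_{jj}-g(L)_{ii})$.

The second term is the composition of the differential of $L\mapsto g(L)$ with the map $Y\mapsto\pr[L,\low Y]$. On the space of all Hermitian matrices, the former is symmetric, being a Hessian. The latter takes values in $\mathcal V$, and it is antisymmetric because
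\[
\tr\big(Y'\pr[L,\low Y]\big)=2\re\tr\big(L\,[\low Y,\low Y']\big).
\]
So the second term has trace zero.

Finally, $\tr L^2$ is conserved, and $\frac d{dt}\log|L_{i,i+N}|^2=g(L)_{i+N,i+N}-g(L)_{ii}$. Adding these contributions gives the lemma.
\end{proof}

For periodic pressures only the boundary terms survive. This is the sense in which Definition \ref{def:Gibbs} describes an equilibrium of all the flows \eqref{eq:Lax}. If $N$ divides $n$, the first $N$ coefficients are $-s_1,\dots,-s_N$. The last ones, read from the end, are the numbers \eqref{eq:s} for the reflected pressures $\tilde p_i=p_{1-i}$.

By Liouville's formula and \eqref{eq:flow}, for bounded measurable $\Psi$,
\begin{equation}\label{eq:Liouville}
\E\,\Psi(L)=\E\Big[\Psi(L(t))\prod_iG_{ii}^{2e_i}\Big].
\end{equation}
Suppose that $g$ has polynomial growth and that $\Psi$ is a polynomial. We can differentiate \eqref{eq:Liouville} at $t=0$ on the invariant set $\|L\|\leq r$ and then let $r\to\infty$. This gives
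\begin{equation}\label{eq:infinitesimal}
\E\Big[V\Psi+\Psi\sum_ie_i\,g(L)_{ii}\Big]=0,
\end{equation}
where $V\Psi$ is the derivative of $\Psi$ along $V$.

\subsection{The law of the spectral data}

We return to the infinite matrix with periodic pressures, and define the scalar measures
\[
\Gamma=\tr(A_0WA_0^\ast),\qquad \nu=\nu_p=\E\,\Gamma=\sum_{j=1}^Ns_j\,\E\,W_{jj}.
\]
The measure $\Gamma$ is random, and $\nu$ has total mass $S$.

\begin{theorem}\label{thm:gamma}
The random measure $\Gamma$ is a gamma process with shape measure $\nu$. That is, for every Borel function $f:\R\to[0,\infty]$,
\begin{equation}\label{eq:gamma}
\E\exp\Big(-\int f\,d\Gamma\Big)=\exp\Big(-\int\log(1+f)\,d\nu\Big).
\end{equation}
\end{theorem}

\begin{proof}
For an $N\times N$ matrix $Y=GG^\ast$, with $G$ lower triangular with positive diagonal, put $\Delta(Y)=\prod_jG_{jj}^{2s_j}$. The substitution $A_0\mapsto A_0G$ gives $\E\exp(-\tr A_0(Y-I)A_0^\ast)=\Delta(Y)^{-1}$. Since $A_0$ is independent of $W$, it is enough to prove that
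\begin{equation}\label{eq:char}
c(g):=\E\,\Delta\big(W(e^g)\big)^{-1}=\exp\Big(-\int g\,d\nu\Big)
\end{equation}
for bounded smooth $g$. Indeed, bounded pointwise limits extend \eqref{eq:char} to bounded Borel $g$, and monotone convergence then gives \eqref{eq:gamma}.

Let $g,g_1$ be bounded and smooth, and let $N$ divide $n$. We write $Y_{\rm top}$ for the upper left $N\times N$ block of $Y$. We use \eqref{eq:Liouville} with $t=1$ and $\Psi(L)=\Delta(e^{g_1}(L)_{\rm top})^{-1}$. By \eqref{eq:flow},
\[
\Psi(L(1))\prod_{j\leq N}G_{jj}^{-2s_j}=\Delta\big(e^{g+g_1}(L)_{\rm top}\big)^{-1}.
\]
Consequently, for the section of size $n$,
\[
\E\,\Delta\big(e^{g_1}(L)_{\rm top}\big)^{-1}=\E\Big[\Delta\big(e^{g+g_1}(L)_{\rm top}\big)^{-1}\prod_{i>n-N}G_{ii}^{2e_i}\Big].
\]
The last product is a continuous function of the lower right $N\times N$ block of $e^{-g}(L)$, and both factors in the bracket are uniformly bounded. By strong resolvent convergence, we make an error tending to zero in probability if we compute the first factor from the first third of the blocks and the second factor from the last third. The two factors are then independent. Letting $n\to\infty$, we obtain $c(g_1)=c(g+g_1)\,\tilde c(g)$, with $\tilde c(g)$ independent of $g_1$.

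The case $g_1=0$ gives $\tilde c(g)=1/c(g)$, so $c(g+g_1)=c(g)c(g_1)$. Hence $t\mapsto c(tg)$ is an exponential function. Its derivative at $t=0$ is $-\sum_js_j\,\E\,W_{jj}(g)=-\int g\,d\nu$, which proves \eqref{eq:char}.
\end{proof}

\begin{rmk}
Multiplicative quasi-invariance is a well known property of the gamma process \cite{TVY}; here it is supplied by the Toda flows. For $N=1$, Theorem \ref{thm:gamma} says that $W$ is a Dirichlet process, see \cite{NTT}.
\end{rmk}

\begin{prop}\label{prop:nu}
We have $\nu_{\tilde p}=\nu_p$. Moreover, for bounded smooth $g$ and for polynomials $f$,
\begin{align}
\int g\,d\mathcal N&=\lim_{\varepsilon\downarrow0}\frac1\varepsilon\Big(\int g\,d\nu_{p+\varepsilon}-\int g\,d\nu_p\Big),\label{eq:dP}\\
\int f'\,d\nu&=\E\sum_{i\leq0<l}L_{il}\,f(L)_{li}.\label{eq:current}
\end{align}
\end{prop}

\begin{proof}
Let $m<n$ be multiples of $N$. Take a section of size $n$ with pressures $p_i+\varepsilon$ for $i\leq m$ and $p_i$ for $i>m$. The only nonzero interior coefficients in Lemma \ref{lem:div} are $e_i=\varepsilon$ for $m<i\leq m+N$. We use \eqref{eq:infinitesimal} with $\Psi=1$ and let $m$ and $n-m$ tend to infinity:
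\[
\int g\,d\nu_{p+\varepsilon}-\int g\,d\nu_{\tilde p}=\varepsilon\,\E\sum_{j=1}^Ng(L^\varepsilon)_{jj}.
\]
Here $L^\varepsilon$ is the matrix on $\Z$ whose pressures are increased by $\varepsilon$ for $i\leq0$. The case $\varepsilon=0$ gives $\nu_{\tilde p}=\nu_p$. We can couple the matrices so that $L^\varepsilon\to L$ entrywise, and \eqref{eq:dP} follows.

For \eqref{eq:current}, take periodic pressures, $g=f$ and $\Psi=\sum_{i\leq m}L_{ii}$, with $m$ and $n-m$ large compared with $N\deg f$. Then $V\Psi=\sum_{i\leq m<l}L_{il}f(L)_{li}$. The terms $f(L)_{ii}$ with $i>n-N$ are independent of the centered variable $\Psi$. For $j\leq N$, Gaussian integration by parts gives
\[
\E\big[\Psi f(L)_{jj}\big]=\E\sum_{i\leq m}\frac{\partial f(L)_{jj}}{\partial L_{ii}}=\E\,f'(L)_{jj}.
\]
Now \eqref{eq:infinitesimal} is \eqref{eq:current}.
\end{proof}

\subsection{Density of states and localization length}

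The next lemma connects the gamma process with the invariant measure for $k=N$.

\begin{lem}\label{lem:link}
For every $E\in\R$ we have $\gamma_N(E)>0$, and for $\eta>0$
\begin{equation}\label{eq:link}
\frac1{Z_N}\int\exp\Big(-\eta^2\sum_{i=1}^N\frac{y_i}{1-y_i}\Big)F_N(y)\,dy=\exp\left(-\int\log\Big(1+\frac{\eta^2}{(x-E)^2}\Big)d\nu(x)\right).
\end{equation}
\end{lem}

\begin{proof}
Take $k=N$. We extend the stationary sequence formed by the orbits of the states and the pairs $(A_n,B_n)$ to all $n\in\Z$. We choose a representative with $K_0=I$ and propagate it in both directions. This gives a solution $U$ of $LU=EU$ on $\Z$ and matrices $K_n>0$ with $K_n-K_{n-1}=U(n)^\ast U(n)$. In particular $U$ is square summable at $-\infty$.

Almost surely $E$ is not an eigenvalue of $L$. Indeed, the corresponding projection has rank at most $2N$ and its diagonal blocks form a stationary sequence, so they vanish. Hence $\xi^\ast K_n\xi\to\infty$ for every $\xi\neq0$. Put
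\[
a_{m,n}=\log\|K_n^{-1/2}K_mK_n^{-1/2}\|\leq0,\qquad m<n .
\]
By monotonicity and compactness, $a_{0,n}\to-\infty$. The array $a_{m,n}$ is stationary, so $a_{-n,0}\to-\infty$ in probability. Thus $K_{-n}\to0$, and
\begin{equation}\label{eq:Gram}
\sum_{n\leq-1}U(n)^\ast U(n)=I-X_0^\ast X_0 .
\end{equation}
The array is also subadditive and integrable, and $\E\,a_{0,n}<0$ for large $n$. So, with positive probability, $\xi^\ast K_n\xi$ grows exponentially for every $\xi\neq0$. Some solution $U\xi$ has exponent at most $\gamma_N$, and therefore $\gamma_N>0$.

Let $L_-$ be the restriction of $L$ to the blocks $n\leq-1$, and let $W_-$ be its spectral matrix measure at the block $-1$. Let $u$ be the restriction of $U$ to these blocks. Then $(E-L_-)u$ equals $A_0X_0$ at the block $-1$ and vanishes elsewhere. The matrix $A_0X_0$ is almost surely invertible. An eigenvector of $L_-$ with eigenvalue $E$ would be orthogonal to $(E-L_-)u$, so it would vanish at the block $-1$, and hence everywhere. Thus $E$ is not an eigenvalue of $L_-$, and the spectral theorem and \eqref{eq:Gram} give
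\[
(X_0X_0^\ast)^{-1}-I=\int\frac{A_0^\ast\,dW_-(x)\,A_0}{(x-E)^2}.
\]
The trace of the left hand side is $\sum y_i/(1-y_i)$, where $y$ has density $F_N/Z_N$. By the reflection $i\mapsto1-i$, Theorem \ref{thm:gamma} and Proposition \ref{prop:nu}, the measure $\tr(A_0^\ast W_-A_0)$ is a gamma process with shape measure $\nu$. Now \eqref{eq:link} is a case of \eqref{eq:gamma}.
\end{proof}

\begin{theorem}\label{thm:DOS}
The measures $\nu$ and $\mathcal N$ have smooth positive densities
\begin{equation}\label{eq:DOS}
\nu'(E)=\frac1{\sqrt{2\pi}}\,\frac{Z_{N-1}}{Z_N},\qquad \rho(E)=\partial\nu'(E),
\end{equation}
and for every $E\in\R$
\begin{equation}\label{eq:loc}
\rho(E)=2\gamma_N(E)\,\nu'(E).
\end{equation}
\end{theorem}

\begin{proof}
We expand \eqref{eq:link} as $\eta\to0$. Let $y'=(y_1,\dots,y_{N-1})$, with $F_0=1$ if $N=1$. From \eqref{eq:Fk},
\[
\lim_{y_N\to1}\sqrt{1-y_N}\,F_N(y',y_N)=2^{-1/2}F_{N-1}(y').
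\]
For $y_N\geq\frac12$ we also have $\sqrt{1-y_N}\,F_N(y',y_N)\leq CF_{N-1}(y')$, because $(y_N-y_i)^2\leq(1-y_i)(1-y_iy_N)$ and $\Phi_p$ changes by a bounded factor when $y_N$ is replaced by $1$.

Consider the integral of $\big(1-\exp(-\eta^2\sum y_i/(1-y_i))\big)F_N$. The region $y_N<\frac12$ contributes $O(\eta^2)$. In the rest we substitute $1-y_N=\eta^2s$ and divide by $\eta$. The integrand is then dominated by $Cs^{-1/2}\min(1,N/s)F_{N-1}(y')$, so the integral tends to
\[
2^{-1/2}Z_{N-1}\int_0^\infty s^{-1/2}(1-e^{-1/s})\,ds=\sqrt{2\pi}\,Z_{N-1}.
\]
Comparing with the right hand side of \eqref{eq:link}, we obtain for every $E$
\[
\lim_{\eta\to0}\frac1{2\pi\eta}\int\log\Big(1+\frac{\eta^2}{(x-E)^2}\Big)d\nu(x)=\frac1{\sqrt{2\pi}}\,\frac{Z_{N-1}}{Z_N}.
\]
The kernel $\frac1{2\pi}\log(1+t^{-2})$ is even, decreasing in $|t|$, and has integral one. Since the limit is finite everywhere, $\nu$ has no singular part, and at Lebesgue points the limit equals its density. This proves the first formula in \eqref{eq:DOS}. The second follows from \eqref{eq:dP} with compactly supported $g$. Finally, Theorem \ref{thm:Lyap} gives $2\gamma_N=\partial\log(Z_{N-1}/Z_N)=\rho/\nu'$. This is \eqref{eq:loc}, and $\rho>0$ by Lemma \ref{lem:link}.
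\end{proof}

Theorems \ref{thm:Lyap} and \ref{thm:DOS} prove \eqref{eq:intro}. For $N=1$, the relation $\rho=\partial\nu'$ is the one in \cite{Spohn,GM}, and \eqref{eq:loc} follows from Spohn's equations and the Thouless formula. Since $\nu$ has no atoms, Theorem \ref{thm:gamma} also shows that $L_+$ has pure point spectrum. Its eigenvalues $x$, marked by their masses $w=\Gamma(\{x\})$, form a Poisson process with intensity $\nu'(x)\,w^{-1}e^{-w}\,dx\,dw$.

\begin{corollary}\label{cor:mean}
The localization length $\ell=N/\gamma_N$ satisfies $\ell\,d\mathcal N=2N\,d\nu$. In particular, its mean over all states is
\[
\frac1N\int\ell\,d\mathcal N=2S=2\sum_{j=1}^Np_j+\frac\beta2N(N-1).
\]
\end{corollary}

\section{Gaussian band matrices}\label{sec:band}

\subsection{The law of Fyodorov and Mirlin}

We now specialize to the two Gaussian models of Remark \ref{rmk:models}. In both, the variances of the entries in a row add up to $\sigma^2+O(1)$, with $\sigma^2$ as follows:
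\[
\begin{array}{l|ccc}
&\sigma^2&2S&c_\beta\\\hline
\text{band matrix, }p_j=\theta&\beta N&\beta N(N+1)/2&2\beta/3\\
\text{Wegner model, }p_j=\theta j&3\beta N/2&\beta N^2&4\beta/3
\end{array}
\]
By Corollary \ref{cor:mean}, the column $2S$ is the exact mean localization length for every $N$. The last column is $c_\beta=\lim 8S/(3N^2)$.

\begin{theorem}\label{thm:FM}
Let $J\subset[-1,1]$ be an interval of positive length, and $J_N=2\sigma J$. In both models,
\[
\lim_{N\to\infty}\frac1{N^2}\,\frac{\int_{J_N}\ell\,d\mathcal N}{\mathcal N(J_N)}
=c_\beta\,\frac{\int_J(1-x^2)^{3/2}\,dx}{\int_J(1-x^2)^{1/2}\,dx}.
\]
That is, the average of $\ell/N^2$ over the states in the window tends to the average of $c_\beta(1-x^2)$ with respect to the semicircle law.
\end{theorem}

\begin{proof}
By Corollary \ref{cor:mean}, the average of $\ell$ is $2N\nu(J_N)/\mathcal N(J_N)$. In the variable $x=E/(2\sigma)$, the measure $\mathcal N/N$ converges weakly to $\frac2\pi\sqrt{1-x^2}\,dx$ by Wigner's moment computation, see \cite{BMP}.

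The moments of $\nu$ are given by \eqref{eq:current}. Its right hand side is the trace of a product of blocks, and it is invariant under block diagonal unitary conjugation. For the Wegner model we may therefore use full Gaussian blocks $A_n$. The odd moments of $\nu$ vanish, since $-L$ has the same law as $L$. For $f(E)=E^{2r+1}$ we expand \eqref{eq:current} by Wick's formula, as a sum over closed walks of length $2r+2$ whose first step crosses from $i\leq0$ to $l>0$.

There are $\mathrm{Cat}_{r+1}=\frac{(2r+2)!}{(r+1)!\,(r+2)!}$ pairings that give a plane tree with $r+2$ free indices. In each of them, the first edge contributes $\sum_{i\leq0<l}\E|L_{il}|^2=S$ and every other edge contributes $\sigma^2+O(1)$. All other terms have at most $r+1$ free indices, each with $O(N)$ values, and they contribute $O(N^{r+1})=o(S\sigma^{2r})$. Hence
\[
\lim_{N\to\infty}\frac1S\int\Big(\frac E\sigma\Big)^{2r}d\nu=\frac{\mathrm{Cat}_{r+1}}{2r+1}=\frac8{3\pi}\int_{-1}^1(2x)^{2r}(1-x^2)^{3/2}\,dx .
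\]
The limit has compact support, so $\nu/S$ converges weakly to $\frac8{3\pi}(1-x^2)^{3/2}dx$. The theorem follows by taking the quotient.
\end{proof}

\begin{rmk}
Formulas \eqref{eq:Lyap}, \eqref{eq:DOS} and \eqref{eq:loc} hold at every energy. Theorem \ref{thm:FM} concerns averages over fixed windows, and we do not prove the pointwise limit $\ell(2\sigma x)/N^2\to c_\beta(1-x^2)$. The exact formulas depend on the distributions in Definition \ref{def:Gibbs}, and we make no claim about other distributions of the entries.
\end{rmk}

\subsection{Example: the $2\times2$ case}

Let $N=2$, $\beta=2$, $E=0$ and $p_1\neq p_2$, and put
\[
z(p)=\int_0^1\frac{y^{p-1}\,dy}{\sqrt{1-y^2}},\qquad\text{so that}\quad z(p)z(p+1)=\frac\pi{2p}.
\]
From \eqref{eq:GN} we get $Z_1=(z(p_1)-z(p_2))/(p_2-p_1)$. Expanding $(1-y_1y_2)^{-1}$ in a geometric series gives
\[
Z_2=\frac1{p_2-p_1}\sum_{m\geq0}\big(z(p_1+m)z(p_2+m+1)-z(p_1+m+1)z(p_2+m)\big).
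\]
With $t_m=z(p_1+m)/z(p_2+m)$, the $m$-th term of the sum equals $\frac{\pi}{2(p_2-p_1)}(t_m+t_m^{-1}-t_{m+1}-t_{m+1}^{-1})$. The sum telescopes, and $t_m\to1$, so $Z_2=\pi Z_1^2/(2z(p_1)z(p_2))$. Theorem \ref{thm:Lyap} gives
\[
\gamma_1(0)=-\frac12\,\partial\log\big|z(p_1)-z(p_2)\big|,\qquad
\gamma_2(0)=-\frac12\,\partial\log\Big|\frac1{z(p_1)}-\frac1{z(p_2)}\Big|.
\]
For the complex Wegner model we have $p=(1,2)$, with $z(1)=\pi/2$, $z(2)=1$, $z'(1)=-\frac\pi2\log2$ and $z'(2)=\log2-1$. Therefore
\[
\gamma_2(0)=\frac{(\pi+2)\log2-\pi}{2(\pi-2)},\qquad\gamma_1(0)=\gamma_2(0)+\frac12,\qquad
\rho(0)=\frac{4\gamma_2(0)}{\sqrt{2\pi}\,(\pi-2)}.
\]
Numerically, $\ell(0)\approx10.81$ and $\rho(0)\approx0.2585$. The large $N$ expressions $c_2N^2$ and $N/(\pi\sigma)$ give $10.67$ and $0.2599$ at $N=2$.

\end{document}
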